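\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\G}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cU}{\mathcal U}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fz}{\mathfrak z}
\newcommand{\sE}{\mathsf E}
\newcommand{\sq}{\mathsf q}
\newcommand{\spp}{\mathsf p}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}

\newtheorem{theorem}{Theorem}[section]
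\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[The marked Poincar\'e determinant determines the geodesic flow]
{The marked Poincar\'e determinant\\ determines the geodesic flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed manifold of dimension at least three. We prove that two negatively curved metrics on $M$ have the same marked Poincar\'e determinant (MPD) if and only if, after one of them is multiplied by a constant, their geodesic flows are smoothly conjugate by a map respecting free homotopy classes. The metrics need not be pinched, generic, or close to each other. Thus the MPD determines the marked length spectrum up to scale, and the MPD rigidity conjecture of Butt, Erchenko, Humbert, Lefeuvre and Wilkinson reduces to the Burns--Katok conjecture. We deduce that every negatively curved metric is determined up to homothety by its MPD, both among nearby metrics and within its whole conformal class.
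\end{abstract}
\maketitle

\section{Introduction}

Butt, Erchenko, Humbert, Lefeuvre and Wilkinson \cite{BEHLW} recently attached a new invariant to a closed negatively curved manifold. Their \emph{marked Poincar\'e determinant} records the factor by which the geodesic flow expands unstable volume around each closed geodesic. They conjectured that it determines the metric up to homothety, and proved local results at hyperbolic metrics. In this paper we identify the information that this invariant carries, for all negatively curved metrics: it is the geodesic flow, up to smooth conjugacy and a constant change of speed.

In all that follows, $M$ is a closed connected manifold of dimension $n\geq3$. A \emph{negatively curved} metric is a $C^\infty$ metric $g$ with negative sectional curvature, and $\phi_g^t$ is its geodesic flow on the unit tangent bundle $S^gM$.

\subsection{Marked Poincar\'e rigidity}
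Each nontrivial free homotopy class $\gamma$ contains one closed $g$-geodesic. Let $\mathcal L_g(\gamma)$ be its length and let $v$ be a unit vector tangent to it. The function $\mathcal L_g$ is the \emph{marked length spectrum}. The \emph{marked Poincar\'e determinant} (MPD) is
\[
\mathcal P_g(\gamma)=\big|\det\big(D_v\phi_g^{\mathcal L_g(\gamma)}|_{E^u}\big)\big|,
\]
where $E^u$ is the unstable bundle. Call $g_1$ and $g_2$ \emph{homothetic} if $\psi^*g_2=cg_1$ for a constant $c>0$ and a diffeomorphism $\psi$ homotopic to the identity. Homothetic metrics have the same MPD.

\begin{conjecture}[\cite{BEHLW}]
Negatively curved metrics with the same MPD are homothetic.
\end{conjecture}

The sphere at infinity $\partial$ of the universal cover $\widetilde M$ does not depend on the metric. Each metric gives it a \emph{visual measure class}, the image of Lebesgue measure on a unit tangent sphere. Our main result is the following.

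\begin{theorem}\label{thm:main}
For negatively curved metrics $g_1,g_2$ on $M$, the following are equivalent.
\begin{enumerate}
\item[(i)] $\mathcal P_{g_1}=\mathcal P_{g_2}$.
\item[(ii)] The visual measure classes of $g_1$ and $g_2$ are not mutually singular.
\item[(iii)] There are $c>0$ and a $C^\infty$ diffeomorphism $\Phi:S^{g_1}M\to S^{g_2}M$ with $\Phi\circ\phi^t_{g_1}=\phi^{ct}_{g_2}\circ\Phi$, which sends each closed geodesic to a freely homotopic one.
\end{enumerate}
In particular, $\mathcal P_{g_1}=\mathcal P_{g_2}$ implies $\mathcal L_{g_2}=c\,\mathcal L_{g_1}$.
\end{theorem}

The equivalence of (i) and (ii) is classical, and (iii) clearly implies (i). The content of the theorem is that (i) implies (iii). In the form (ii)$\Rightarrow$(iii), it is a variable curvature counterpart of the step in Mostow rigidity that passes from absolute continuity of the boundary map to its smoothness.

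Through Theorem~\ref{thm:main}, rigidity theorems for the marked length spectrum become rigidity theorems for the MPD. The first consequence is local rigidity at every metric.

\begin{theorem}\label{thm:local}
Let $g_0$ be any negatively curved metric on $M$. There are $N=N(n)$ and $\eps>0$ such that a smooth metric $g$ with $\|g-g_0\|_{C^N}<\eps$ satisfies $\mathcal P_g=\mathcal P_{g_0}$ if and only if it is homothetic to $g_0$.
\end{theorem}

\begin{theorem}\label{thm:global}
Let $g_0$ and $g$ be negatively curved metrics on $M$ with $\mathcal P_g=\mathcal P_{g_0}$. If $g$ is conformal to $g_0$, then $g$ is a constant multiple of $g_0$. If $g_0$ is locally symmetric, then $g$ is homothetic to $g_0$.
\end{theorem}

\begin{remark}
In \cite{BEHLW}, $g_0$ is hyperbolic, $g$ is close to $g_0$, and one of three further hypotheses is needed: the normalized total scalar curvatures agree, the Lichnerowicz Laplacian of $g_0$ is injective on trace-free divergence-free tensors, or $g$ is conformal to $g_0$. All three results are special cases of Theorems~\ref{thm:local} and~\ref{thm:global}. For surfaces the conjecture was already known, as explained in \cite{BEHLW}.
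\end{remark}

\subsection{Marked length spectrum rigidity}
Burns and Katok \cite{BK} conjectured that $\mathcal L_g$ determines a negatively curved metric up to isometry. This was proved for surfaces by Otal \cite{Ot90} and Croke \cite{Cr}, within a conformal class by Katok \cite{Ka}, and when one metric is locally symmetric by Hamenst\"adt \cite{Ha}, using \cite{BCG}. Guillarmou and Lefeuvre \cite{GL} proved it near every negatively curved metric.

We do not prove the conjecture of \cite{BEHLW} in full. Theorem~\ref{thm:main} shows that it is equivalent to the special case of the Burns--Katok conjecture in which the two geodesic flows are already known to be smoothly conjugate. That case remains open.

\subsection{Smooth rigidity and entropy rigidity}
Conjugate contact Anosov flows are smoothly conjugate in dimension three \cite{FO}, and in higher dimensions under bunching hypotheses \cite{GRH24,GRH26}. Here we start from Jacobians instead of periods, and the Anosov splitting is only H\"older continuous. For general Anosov systems in higher dimensions, even the full eigenvalue data do not determine the smooth conjugacy class, by the examples of de la Llave \cite{dL}. Our proof excludes such examples by using the sphere at infinity.

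The work closest in method is the proof of Katok's entropy conjecture by OpenAI \cite{OAI}. It concerns a single metric for which $\log\mathcal P_g$ is proportional to $\mathcal L_g$. We take several ideas from it: the contracting dynamics on jets of leaves with densities, a Lie algebra of formal symmetries containing the dilation given by the Lyapunov exponents, estimates by sampling on stable plaques, and the exclusion of flat configurations by the geometry at infinity. In \cite{OAI} the entropy hypothesis constrains the symmetry algebra. We have no hypothesis on either metric alone, so we need a structure theorem valid for every negatively curved metric, and a way to compare two such algebras. No statement of \cite{OAI} is used below. The study of invariant structures through formal symmetries goes back to Gromov \cite{Gr} and, for Anosov flows, to Benoist, Foulon and Labourie \cite{BFL}.

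\subsection{Strategy of the proof}
The two metrics put two smooth symplectic structures on the space $\G$ of geodesics. The main task is to prove that the two smooth structures coincide.

\subsubsection*{Formal symmetries}
At almost every point of $\G$, the Lyapunov exponents define a formal Hamiltonian. Transporting these Hamiltonians along stable and unstable leaves generates a transitive Lie algebra $\fg$. The infinitesimal change of the unstable Jacobian under a Hamiltonian flow defines a linear form $\chi$ on $\fg$. We show that equal MPDs give an isomorphism between the pairs $(\fg,\chi)$ of the two metrics, modulo constants. The smooth structures then agree, provided that $\chi$ determines the isotropy subalgebra.

\subsubsection*{The sphere at infinity}
For an abstract transitive algebra this last property can fail. In each case of failure there is a formal invariant foliation whose leaves are flat or are modeled on elliptic adjoint orbits. We realize these formal leaves as actual submanifolds of $\G$, and rule them out using the compactness of $\partial$. What remains is a product of full Hamiltonian algebras and a semisimple algebra, for which the property holds.

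\subsection*{Organization of the paper}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:formal} constructs $\fg$, and Section~\ref{sec:lin} uses the equality of the MPDs. Section~\ref{sec:infty} contains the two global obstructions, and Section~\ref{sec:structure} the structure of $\fg$. The theorems are proved in Section~\ref{sec:rigidity}.

\section{Preliminaries}\label{sec:prelim}

\subsection{The space of geodesics}
Put $d=n-1$ and $\Gamma=\pi_1(M)$. Let $\G$ be the set of pairs $x=(x_-,x_+)$ of distinct points of $\partial$. A negatively curved metric identifies $\G$ with the orbit space of the geodesic flow on $S\widetilde M$. This gives $\G$ a smooth structure and an exact symplectic form $\omega$. The strong unstable and stable leaves project diffeomorphically onto the Lagrangian submanifolds
\[
W^u(x)=\{y:y_-=x_-\},\qquad W^s(x)=\{z:z_+=x_+\},
\]
with tangent spaces $E^u$ and $E^s$. A subspace of $T_x\G$ is \emph{split} if it is the sum of its intersections with $E^u$ and $E^s$. The flip $\sigma(x_-,x_+)=(x_+,x_-)$ is smooth, reverses $\omega$, and exchanges the two foliations.

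``Almost every'' refers to the Liouville measure class on $\G$. It is the square of the visual class, it induces the Lebesgue class on the leaves, and $\Gamma$ acts ergodically. We use freely the Liv\v sic theorem, the minimality of the strong foliations in $SM$, and the fact that the jets of the leaves vary continuously.

Fix a large $T$ and let $f=\phi_g^T$, which is ergodic for Liouville measure. To each $v\in S\widetilde M$ over $x\in\G$, attach a chart $(q,p)\in\R^d\times\R^d$ of $\G$ centered at $x$, coming from a transversal to the flow at $v$ of fixed small size. We choose these charts measurably, equivariantly, and with uniform $C^r$ bounds for every $r$. We require the axes $\{p=0\}$ and $\{q=0\}$ to be pieces of $W^u(x)$ and $W^s(x)$, and we call them \emph{plaques}.

Once $v$ is chosen, the \emph{chart of time $k$} at $x$ is the chart of $f^kv$, and $|\cdot|_k$ is the norm of a jet in this chart. When $x$ ranges over a compact set, so does $v$. The transitions between consecutive times are uniformly smooth. For large $T$, the unstable plaque of time $k+1$ is mapped into that of time $k$ by a $\frac12$-contraction, and so is the stable plaque of time $k-1$ into that of time $k$. Thus, as $k\to\infty$, the unstable plaques of time $-k$ exhaust $W^u(x)$, while the stable plaques of time $-k$ shrink to $x$.

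When two metrics are present, an index $i=1,2$ distinguishes them and time refers to $g_1$. The $g_2$-charts are attached through a H\"older orbit equivalence covering the identity of $\G$. The two charts of a given time then differ by a uniformly bi-H\"older map.

\subsection{Densities on the leaves}
Each unstable leaf carries its Sinai--Ruelle--Bowen density $\nu^u$, defined up to a constant factor. It is the normalized limit, as $k\to\infty$, of the Lebesgue densities of the plaques of time $-k$. Reversing time gives $\nu^s$ on stable leaves. These densities are smooth, and the derivatives of their logarithms along the leaves are continuous and uniformly bounded in the charts.

Suppose that two $d$-dimensional submanifolds $L,L'$, with densities $\nu,\nu'$, meet transversally at one point. For bases $e,e'$ of their tangent spaces there, put
\[
K(L,L')=\log\frac{|\omega^d(e,e')|}{\nu(e)\,\nu'(e')}.
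\]
Leaves always carry the densities $\nu^s$ and $\nu^u$.

\begin{lemma}\label{lem:K}
The visual classes of $g_1$ and $g_2$ are equal if $\mathcal P_{g_1}=\mathcal P_{g_2}$, and mutually singular otherwise. In the first case the densities can be normalized so that
\[
K_1(W^s(w),W^u(w))=K_2(W^s(w),W^u(w))\quad\text{for all }w\in\G.
\]
\end{lemma}

\begin{proof}
Liouville measure is the equilibrium state of minus the unstable Jacobian, a potential of pressure zero with periods $-\log\mathcal P_g$ \cite{BR}. This description is preserved by H\"older time changes. Two equilibrium states of H\"older potentials of pressure zero are equal if the periods agree, and mutually singular otherwise. This proves the first assertion; see also \cite{Le}.

If the periods agree, the Liv\v sic theorem gives a continuous $\Gamma$-equivariant identification of the densities on $E_1^u$ with those on $E^u_2$. By duality through $\omega_1$ and $\omega_2$, it gives one for $E^s$. Under it, $\nu_1^u/\nu^u_2$ is constant along each unstable leaf. Indeed, two points of the leaf converge to each other in the charts of time $-k$, where the identification is uniformly continuous. The same holds for $\nu^s$. Normalize these constants to be $1$.
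\end{proof}

For a smooth function $H$ near $w\in\G$, let $X_H=\{H,\cdot\}$ be its Hamiltonian vector field, with flow $\psi_t$. Define
\begin{equation}\label{eq:box}
\Box H(w)=\frac d{dt}\Big|_{t=0}K\big(\psi_tW^s(w),W^u(w)\big).
\end{equation}
This is a $\Gamma$-invariant linear differential operator of order two which kills constants. Its coefficients are continuous and uniformly bounded in the charts. If $dH(w)=0$, then $\Box H(w)$ is the trace of the $E^s$-block of the linearization of $X_H$ at $w$.

\subsection{Two lemmas from calculus}
The first is the linear part of the theory of nonstationary normal forms \cite{GK,KS,Me}. Terms written $o(k)$ may depend on the order of differentiation.

\begin{lemma}\label{lem:ext}
For $k\ge1$, let $F_k$ be a $\theta$-contraction of a Euclidean ball fixing its center $0$, with $\theta<1$, and let $A_k$ be a matrix-valued function. Assume that both are bounded in every $C^r$, uniformly in $k$. Put $T_ks=A_k\cdot(s\circ F_k)$.
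\begin{enumerate}
\item[(a)] There is $\kappa$, independent of $r$, such that a product of $m$ consecutive operators $T_k$ has norm at most $C_r\kappa^m$ on $C^r$. On functions vanishing to order $r$ at $0$, its norm is at most $C_r(\kappa\theta^r)^m$.
\item[(b)] Let $\hat s_k$ be formal series at $0$ with $\hat s_{k-1}=T_k\hat s_k$, each of whose coefficients is at most $e^{\la k+o(k)}$. There are unique smooth functions $s_k$ with these Taylor series such that $s_{k-1}=T_ks_k$ and $\|s_k\|_{C^r}\le e^{\la k+o(k)}$ for all $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the chain rule and induction on $r$, a composition of $m$ of the $F_k$ has $C^r$ norm at most $C_r\theta^m$. This gives (a). For (b), take $r$ with $\kappa\theta^re^\la<1$, and let $P_k$ be the Taylor polynomial of $\hat s_k$ of degree $r-1$. By (a), the series
\[
s_k=P_k+\sum_{m\ge0}T_{k+1}\cdots T_{k+m}\,(T_{k+m+1}P_{k+m+1}-P_{k+m})
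\]
converges in $C^r$ with the required bound. Also by (a), a solution with this growth which vanishes to order $r$ is zero. So $s_k$ is unique and independent of $r$.
\end{proof}

\begin{lemma}[Campanato \cite{Ca}]\label{lem:camp}
Let $u$ be a bounded function on a ball. Suppose that for each $s$ there are $C$ and $D$ such that, on every ball of radius $\delta$, $u$ is within $C\delta^s$ of a polynomial of degree at most $D$. Then $u$ is smooth, with interior bounds depending only on these constants and $\sup|u|$.
\end{lemma}

\begin{proof}
Take $s$ not an integer. At a given center, the polynomials for $\delta$ and $\delta/2$ have $j$-th derivatives differing by $O(\delta^{s-j})$. Summing over dyadic scales gives a Taylor expansion of $u$ at each point, with uniform remainder $O(\delta^s)$. The converse of Taylor's theorem applies.
\end{proof}

\section{Formal symmetries of the geodesic flow}\label{sec:formal}

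In this section we work with one metric. A \emph{good} point is a point of a set of full measure, which we shrink countably many times. We arrange that almost every point of the two leaves of a good point is good.

\subsection{Weights}
Let $\cO_x$ be the Poisson algebra of formal Taylor series at $x$, with its maximal ideal $\fm$ and the $\fm$-adic topology. The Oseledets theorem splits each space of jets $\cO_x/\fm^{r+1}$ into subspaces on which
\[
|H|_k=e^{-\la k+o(k)}\qquad(k\to\pm\infty).
\]
We call $\la$ the \emph{weight}. Truncation respects weights, and products and Poisson brackets add them, because these operations are bounded in the charts. So there are homogeneous formal coordinates $\sq_i,\spp_i$, of weights $\la_i$ and $-\la_i$, where $\la_i>0$ are the Lyapunov exponents. The leaves through $x$ are $\{\spp=0\}$ and $\{\sq=0\}$.

Multiplication by the weight is a derivation of the Poisson algebra $\cO_x$. Hence it equals $X_{\sE_x}$ for a unique $\sE_x\in\fm^2$, the \emph{Euler Hamiltonian}. Its linear part is invertible.

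The coordinates $(e^{\la_ik}\sq_i,e^{-\la_ik}\spp_i)$ differ from the chart of time $k$ by a formal diffeomorphism whose jets, and those of its inverse, are $e^{o(k)}$. Therefore, on any space of jets naturally attached to $x$, the Oseledets splitting is the eigenspace decomposition of $X_{\sE_x}$.

A \emph{field} is a measurable $\Gamma$-invariant family of closed subspaces $\cV_x\subset\cO_x$. A measurable invariant subbundle of a cocycle is the sum of its intersections with the Oseledets spaces. So a field contains the homogeneous components of its elements and is normalized by $\sE_x$. The dimensions of its truncations $j^r\cV_x$ are constant almost everywhere.

\subsection{Transport along the leaves}
Let $\cO_{x,\le\la}$ consist of the series all of whose weights are at most $\la$. An element \emph{has negative weights} if it lies in $\cO_{x,\le0}$ and its component of weight $0$ vanishes. A \emph{formal function along} a leaf is a smooth function near the leaf, modulo functions vanishing on it to infinite order.

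\begin{lemma}\label{lem:transport}
Let $x$ be good.
\begin{enumerate}
\item[(a)] Each $H\in\cO_{x,\le\la}$ extends uniquely to a formal function along $W^u(x)$ whose jets on the unstable plaque of time $-k$ are at most $e^{\la k+o(k)}$. Extension respects products and brackets. For good $y\in W^u(x)$ it gives a homeomorphism $\tau_{xy}:\cO_{x,\le\la}\to\cO_{y,\le\la}$, with inverse $\tau_{yx}$.
\item[(b)] The extensions of the $\sq_i$ identify $W^u(x)$ with $\R^d$, and $X_{\sE_x}$ with $\sum\la_i\sq_i\partial_{\sq_i}$. The fields $X_H$, for $H$ with negative weights, are tangent to $W^u(x)$. Any Lie algebra of such fields generates a unipotent group of polynomial maps of $W^u(x)$, whose orbits are closed.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:ext}(b) to the $l$-jet of $H$, viewed as a section of the jet bundle over the plaques of time $-k$. The identities saying that these sections are the jets of one formal function hold formally at $x$, so they hold everywhere by uniqueness. The same argument applies to products and brackets. The growth condition does not depend on the base point, and at $y$ it says that all weights are at most $\la$. If $H\in\cO_{x,\le\la}\cap\fm^R$ with $R$ large, then $H$ vanishes to high order in $\spp$. So does its extension, which proves continuity.

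On the plaque of time $-k$, the map $(e^{-\la_ik}\sq_i)$ has $C^2$ norm $e^{o(k)}$, and the inverse of its derivative at $0$ has norm $e^{o(k)}$. So it is a diffeomorphism from the ball of radius $e^{-\eps k}$ onto a set containing the ball of radius $e^{-2\eps k}$. Letting $k\to\infty$ shows that $\sq$ is a global chart. If $H$ has negative weights, it vanishes on the Lagrangian $W^u(x)$, and $X_H$ is a polynomial field on it which lowers the weighted degree. Orbits of unipotent groups on affine space are closed.
\end{proof}

The same statements hold along stable leaves, with the signs of the weights reversed. We use the same letter for $H$ and its extension.

\begin{definition}
A field $\cV$ is \emph{parallel} if $\tau_{xy}(\cV_x\cap\cO_{x,\le\la})\subset\cV_y$ for all $\la$ and all good $x,y$ on a common unstable leaf, and if the analogous condition holds on stable leaves.
\end{definition}

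For a parallel field, write $\cV^u(x_-)$ and $\cV^s(x_+)$ for the resulting spaces of formal functions along $W^u(x)$ and $W^s(x)$.

\begin{lemma}\label{lem:agree}
Let $\cV$ be parallel. The $r$-jets of elements of $\cV^u(\xi)$ form a smooth bundle over the whole unstable leaf of $\xi$, and likewise for $\cV^s(\eta)$. The two bundles agree at $(\xi,\eta)$ for all distinct $\xi,\eta$ in a subset of $\partial$ of full measure.
\end{lemma}

\begin{proof}
The rank is lower semicontinuous and constant almost everywhere, so it is maximal at a good point $x$. It is invariant under the flow of $X_{\sE_x}$, which contracts the leaf to $x$ in negative time. So it is constant.

For almost every $\eta$, the bundles agree at $(\xi',\eta)$ for almost every $\xi'$. By Lusin's theorem, almost every $\xi$ lies in a compact set on which the first bundle depends continuously on $\xi'$, uniformly on compact sets, and lies in the support of the measure restricted to that set. Let $\xi'\to\xi$ within the set.
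\end{proof}

\subsection{The symmetry algebra}
Countable intersections of parallel fields are parallel. By minimizing the dimensions of the truncations, we obtain a smallest parallel field $\fg$ containing $\sE$ and the constants. It is preserved by the flip.

\begin{proposition}\label{prop:g}
The field $\fg$ normalizes every parallel field, and in particular it is a field of Lie algebras. It is transitive: $\{X_H(x):H\in\fg_x\}=T_x\G$.
\end{proposition}

\begin{proof}
Transport respects brackets, and finite sums of homogeneous elements are dense in a field. So the normalizer of a parallel field is parallel. It contains $\sE$, hence $\fg$.

Let $\cD_x=\{X_H(x):H\in\fg_x\}$. By Lemma~\ref{lem:agree}, $\cD$ is a smooth bundle along $W^u(x)$, and it contains the section $\sum\la_i\sq_i\partial_{\sq_i}$. Approaching $x$ from every direction gives $E^u_x\subset\cD_x$. Similarly $E^s_x\subset \cD_x$.
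\end{proof}

Let $\fl=(\fg_x\cap\fm^2)/(\fg_x\cap\fm^3)\subset\mathfrak{sp}(T_x\G)$ be the linear isotropy algebra. We recall a standard property of transitive algebras; see \cite{GS,Gu68}.

\begin{lemma}\label{lem:homog}
Every $\fg_x$-invariant $\cO_x$-submodule of a formal tensor or jet bundle is a subbundle, and there is a formal frame in which all such subbundles have constant coefficients. Invariant subbundles of a tensor bundle correspond bijectively to $\fl$-invariant subspaces of its fiber.
\end{lemma}

Indeed, choose fields $X_1,\dots,X_{2d}$ from $\fg_x$ that are independent at $x$, and send a section $s$ to the power series $(\exp(\sum t_iL_{X_i})s)(x)$. This map identifies an invariant submodule with the power series taking values in its fiber.

\begin{lemma}\label{lem:natural}
Let $\fa_x\subset\cO_x$ be a field normalized by $\fg_x$. Suppose that every continuous Poisson isomorphism $\cO_x\to\cO_y$ taking $\fg_x$ to $\fg_y$ takes $\fa_x$ to $\fa_y$. Then $\fa$ is parallel.
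\end{lemma}

\begin{proof}
Let $y\in W^u(x)$. For $H$ homogeneous of weight $\la$, let $\tau^0H$ be the component of weight $\la$ of $\tau_{xy}H$. The map $\tau^0$ respects products and brackets, is continuous on each weight space, and sends $\sq_i,\spp_i$ into $\fm$. So it extends to a Poisson isomorphism $\cO_x\to\cO_y$ preserving weights. It takes $\sE_x$ to $\sE_y$ and $\fg_x$ to $\fg_y$, hence $\fa_x$ to $\fa_y$.

The closed space $\tau_{xy}(\fa_x\cap\cO_{x,\le\la})$ is normalized by $\sE_y$, because $\tau_{yx}\sE_y\in\fg_x$. So it is the closed span of its homogeneous elements. If $H$ is one of them, then $H$ is the image under $\tau^0$ of the top component of $\tau_{yx}H\in\fa_x$. Thus $H\in\fa_y$. Stable leaves are treated in the same way.
\end{proof}

The proof also shows that having negative weights does not depend on the base point in $W^u(x)$, and that
\begin{equation}\label{eq:EE}
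\tau_{yx}\sE_y-\sE_x\ \text{ has negative weights.}
\end{equation}

\section{Linearization of the Poincar\'e determinant}\label{sec:lin}

In this section $\mathcal P_{g_1}=\mathcal P_{g_2}$. By Lemma~\ref{lem:K}, the two metrics have the same null sets in $\G$. Measuring time with $g_1$ multiplies the weights of $g_2$ by a constant, by the ergodic theorem. The identification of unstable densities shows that the sums $\sum\la_i$ of the two metrics are then equal.

The definitions of Section~\ref{sec:formal} apply to subspaces of $\cO_x^1\oplus\cO^2_x$. Let $\fg^{12}$ be the smallest parallel field containing $\sE=(\sE_1,\sE_2)$ and the constants. As before, it is a field of Lie algebras. Images and preimages of parallel fields under the two projections are parallel, so $\fg^{12}$ projects onto the symmetry algebras $\fg^1$ and $\fg^2$. For $H=(H_1,H_2)$, write $\Box H=\Box_1H_1-\Box_2H_2$.

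\begin{proposition}\label{prop:chi}
For almost every $x$ and every $H\in\fg_x^{12}$, we have $\Box H(x)=0$.
\end{proposition}

A function is \emph{flat} at $x$ if it is $O(\operatorname{dist}(\cdot,x)^N)$ for all $N$. This does not depend on which smooth structure is used. Let $\fk_x$ be the set of formal pairs $H$ for which $\Box H$ is flat at $x$, for one and hence every smooth representative. Each order of vanishing depends on a finite jet of $H$, so $\fk$ is a field. It contains the constants. The proposition follows from the next two lemmas.

\begin{lemma}
The field $\fk$ is parallel.
\end{lemma}

\begin{proof}
Fix $N$, and take $R\ge N$ large. Since $j^{R-1}\fk_x$ is finite dimensional, there is a finite measurable function $L(v)$ such that, in the chart of $v$,
\begin{equation}\label{eq:flat}
|\Box H(w)|\le L(v)\,\|H\|_{C^R}\operatorname{dist}(w,x)^N\quad\text{whenever } j_x^{R-1}H\in j^{R-1}\fk_x .
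\end{equation}
Let $H\in\fk_x$ have weights at most $\la$, and let $y\in W^u(x)$. Choose a smooth representative of the extension of $H$ near $y$, and a point $w$ at small distance $\rho$ from $y$. Let $\eps>0$ be a small constant, independent of $N$. By the ergodic theorem, we can choose $k$ between $\eps\log(1/\rho)$ and $2\eps\log(1/\rho)$ for which $L(f^{-k}v)$ is bounded independently of $\rho$.

In the chart of time $-k$ at $x$, the point $w$ is within $C2^{-k}$ of the origin. Let $H'$ be the extension of $H$, truncated at order $R$ in $p$ in this chart. By \eqref{eq:flat} and Lemma~\ref{lem:transport}, $|\Box H'(w)|\le e^{\la k+o(k)}2^{-Nk}$.

The difference $H'-H$ vanishes to order $R$ at $y$. Its derivatives of order $R$ in a fixed chart at $y$ are $O(e^{C(R+1)k})$, with $C$ independent of $R$. For small $\eps$, this gives $\Box(H'-H)(w)=O(\rho^{cR})$ with $c>0$ independent of $R$. Since $N$ is arbitrary, $\Box H$ is flat at $y$. The stable case is symmetric.
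\end{proof}

\begin{lemma}
For almost every $x$, we have $\sE_x\in\fk_x$.
\end{lemma}

\begin{proof}
We will differentiate the identity of Lemma~\ref{lem:K} along the Euler field, moving the stable leaf only. The Euler flow does not permute the stable leaves, so this requires an argument.

\emph{Step 1: jets of stable leaves.} Fix $r$. For each metric, consider submanifolds transverse to $W^u(x)$, with a density given up to a constant. In a chart, such an object is a graph $q=Q(p)$ with density $e^{b(p)}|dp|$. Record the $(r+1)$-jet of $Q$ and the $r$-jet of $b$ modulo constants, at $p=0$. Let $\mathcal J$ be the product of these two jet spaces. Each $y\in W^u(x)$ defines a point $\hat y\in\mathcal J$, given by the jets of $W^s(y)$ for both metrics. We put the origin at $\hat x$.

Passing from time $k+1$ to time $k$ induces a uniformly smooth map of $\mathcal J$. Its derivative at the origin is triangular when the derivatives of $Q$ and then those of $b$ are listed by order. The diagonal blocks have norm at most $\frac12$. After rescaling the coordinates, the map is a $\frac23$-contraction of a ball of uniform size. Let $B_k$ be the set of $\hat y$ with $y$ in the unstable plaque of time $k+k_0$. For a suitable constant $k_0$, the set $B_k$ lies in the ball of time $k$. So it has diameter $O((2/3)^k)$ at time $0$.

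\emph{Step 2: a Bernstein inequality.} Represent each $\sE_i$ by a smooth function vanishing on $W^u(x)$. Their flows preserve $W^u(x)$ and induce a vector field $Z$ on $\mathcal J$. On formal functions at the origin of $\mathcal J$, the field $Z$ is multiplication by the weight, and the coordinates have positive weights.

For $\la>0$, Lemma~\ref{lem:ext} extends the formal functions with weights at most $\la$ to a finite-dimensional space $V$ of smooth functions, compatibly with the changes of time. Let $Z_0$ be multiplication by the weight on $V$. The elements of $V$ that vanish on $B_k$ for some $k$ form a measurable invariant subbundle, which is therefore preserved by $Z_0$. Since $V$ is finite dimensional, there are measurable $k_1$ and $L$ with $\sup_{B_{k_1}}|Z_0P|\le L\sup_{B_0}|P|$ for $P\in V$. By the ergodic theorem, we can take $k_1$ and $L$ constant and obtain
\begin{equation}\label{eq:bern}
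\sup_{B_{k+k_1}}|Z_0P|\le L\sup_{B_k}|P|\qquad(P\in V)
\end{equation}
for all $k$ in a set of positive density.

\emph{Step 3: differentiation.} Let $z$ lie in the stable plaque of time $-k$ at $x$. For $j\in\mathcal J$ near $0$, let $L_1,L_2$ be its polynomial representatives in the charts of time $0$, and put
\[
\Phi_z(j)=\big[K_1(L_1,W^u(z))-K_1(L_1,W^u(x))\big]-\big[K_2(L_2,W^u(z))-K_2(L_2,W^u(x))\big].
\]
These functions are smooth, uniformly in $z$. Let $\hat y\in B_k$ and $w=(z_-,y_+)$. The point $w$ is within $O((2/3)^k)$ of $W^u(x)$. So replacing $W^s(y)$ by its polynomial representative changes $K_i$, and its derivative along the Euler flow, by $O((2/3)^{rk})$. Lemma~\ref{lem:K} and \eqref{eq:box} give
\[
\Phi_z(\hat y)=O((2/3)^{rk}),\qquad Z\Phi_z(\hat y)=\Box\sE(w)-\Box\sE(y)+O((2/3)^{rk}).
\]
Let $P\in V$ be the part of weights at most $\la$ of the Taylor series of $\Phi_z$. For $\la$ large, $\Phi_z-P$ and $Z\Phi_z-Z_0P$ vanish to order $r$ at the origin, uniformly in $z$. Thus $P=O((2/3)^{rk})$ on $B_k$. By \eqref{eq:bern}, $Z\Phi_z=O((2/3)^{rk})$ on $B_{k+k_1}$.

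For $w$ near $x$, we can choose an admissible $k$ comparable to $-\log\operatorname{dist}(w,x)$, with constants independent of $r$. Hence $\Box\sE(w)-\Box\sE(y)$ is flat at $x$, where $y=(x_-,w_+)$.

Finally, $K_i$ is invariant under symplectic maps, so $\Box_i\sE_i(y)$ is minus the divergence of $X_{\sE_i}$ on $W^u(x)$ with respect to $\nu^u_i$. The Taylor series of $\nu_i^u$ spans an invariant line, so it is an eigenvector of $X_{\sE_i}$. The divergence is therefore the sum of the positive weights, up to a flat function. These sums agree, so $\Box\sE(y)$ is flat too.
\end{proof}

\section{Obstructions from the sphere at infinity}\label{sec:infty}

We return to a single metric. We show that two kinds of parallel fields cannot exist. In both cases we first turn formal data along a good stable leaf into actual smooth objects.

\subsection{Sampling}
Let $\cV$ be a parallel field and fix $r_0\ge0$. A \emph{frame} at a good point $z$ is a finite family $G^l\in\cV^u(z_-)$ such that the $r_0$-jets at $z$ of the $X_{G^l}$ form a basis of the $r_0$-jets of the fields $X_H$, $H\in\cV_z$. We require that the members with negative weights span the part with negative weights. Frames exist, since we may take homogeneous elements, and they remain frames at nearby good points of $W^u(z)$. The \emph{$r$-size} of a frame in a chart is the maximum of $1$, the norms of its $r$-jets at $z$, and the inverse of the Gram determinant of this basis.

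\begin{lemma}\label{lem:sample}
Let $W$ be the stable leaf of a good point. Consider functions $u$ on the stable plaques of time $-k$ centered in a compact subset of $W$. Assume the following.
\begin{enumerate}
\item[(a)] $\|u\|_{C^r}\le C_re^{Ck}$ for all $r$, with $C$ independent of $r$.
\item[(b)] For some $a\in\R$ and some $r_1$, we have $|u(z)|\le C\Theta^Ce^{ak}$ at every good point $z$ of the plaque that has a frame of $r_1$-size $\Theta$.
\end{enumerate}
Then $\|u\|_{C^r}\le e^{ak+o(k)}$ for all $r$.
\end{lemma}

\begin{proof}
There are $\rho>0$ and a set $Y\subset SM$ of positive measure whose points have frames of bounded size along their unstable $\rho$-balls. We may assume that $Y$ lies in a product box much smaller than $\rho$. By minimality, every strong stable ball of a fixed large radius crosses this box. By absolute continuity, it meets the weak unstable $\rho$-balls of $Y$ in a set of positive measure.

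A $\delta$-ball in a stable plaque contains such a large ball after $O(\log(1/\delta))$ backward steps. Each step changes the size of a frame by a bounded factor. So every $\delta$-ball in our plaques contains a good point with a frame of size $O(\delta^{-C'})$.

Polynomial interpolation gives $\sup|u|\le C_r(\sup_{\mathcal N}|u|+\delta^r\|u\|_{C^r})$ for any $\delta$-dense set $\mathcal N$, when $\delta$ is small. Take $\delta=e^{-\eps k}$ and then $r$ large. As $\eps$ is arbitrary, $\sup|u|\le e^{ak+o(k)}$. Interpolating between this bound and (a) for a high order bounds the derivatives.
\end{proof}

Hypothesis (a) holds for any fixed jet of a formal function along $W$, by Lemma~\ref{lem:ext}(a). Hence it also holds for polynomials in such jets with uniformly smooth coefficients.

\subsection{Flat foliations}

\begin{proposition}\label{prop:flat}
Let $\fa$ be a parallel field with $\{\fa_x,\fa_x\}\subset\R$, and let $\cD_x=\{X_H(x):H\in\fa_x\}$. Then either $\cD\subset E^u$ almost everywhere, or $\cD\subset E^s$ almost everywhere.
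\end{proposition}

\begin{proof}
The space $\cD_x$ is split. Suppose that its unstable and stable parts have dimensions $d_u,d_s>0$. Applying the flip if necessary, assume $d_s\ge d_u$. The fields $X_H$, $H\in\fa_z$, commute. By Proposition~\ref{prop:g} and Lemma~\ref{lem:homog}, they generate a formal subbundle. So if some of them form a basis of $\cD_z$, every other one is a combination of these whose coefficients are \emph{first integrals}, that is, are killed by all the $X_H$.

Fix a good point $x$ and put $W=W^s(x)$. Choose homogeneous elements of $\fa_x$ whose fields at $x$ are bases of $\cD_x\cap E^s$ and $\cD_x\cap E^u$. Let $\A^s$ and $\A^u$ be their spans, and $\A=\A^s\oplus\A^u$. By Lemma~\ref{lem:transport}, the orbits $A\subset W$ and $B\subset W^u(x)$ of $x$ under $\A^s$ and $\A^u$ are closed embedded copies of these vector spaces. By Fubini's theorem, we may assume that almost every point of $A$ and of $B$ is good.

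Extend $\A$ along $W$. Let $\Omega\subset W$ be the open set where $H\mapsto X_H(z)$ is injective on $\A$. It contains $A$, because the fields commute. The image of this map is split at good points, hence on all of $\Omega$. So
\[
\A^u_z=\{H\in\A:X_H(z)\in E^u\}
\]
is a complement of $\A^s$ that depends continuously on $z\in\Omega$.

\emph{Step 1: translates of the stable leaf.} As a formal series in $H\in\A$, the submanifold $\exp(X_H)\Omega$ is well defined, and it carries the fields $X_{H'}$ for $H'\in\A$. We claim that these series come from actual smooth objects, defined for all $H\in\A$.

At a good point $z\in\Omega$, take a frame $G^l$ with $r_0=0$, in which $G^1,\dots,G^{d_u}$ have negative weights. Write
\[
X_H=Z_H+Z'_H,\qquad Z_H=\sum_{l\le d_u}a^H_lX_{G^l},
\]
where $Z_H'$ is a combination of the fields of $\A^s$. All coefficients are first integrals, and $Z'_H$ is tangent to $W$. Therefore
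\begin{equation}\label{eq:model}
\exp(X_H)W=\exp(Z_H)W,\qquad dH|_W=\sum_{l\le d_u}a_l^H\,dG^l|_W .
\end{equation}
The flows of $X_{G^1},\dots,X_{G^{d_u}}$ are complete on the formal neighborhood of $W^u(z)$. Use them to spread the germs of $X_{H'}$ and $a^H_l$ along the orbit of $z$. Then $\exp(Z_H)W$ makes sense for every $H\in\A$, as a formal submanifold at the point $\exp(Z_H)z\in W^u(z)$, carrying the fields $X_{H'}$. We call this the \emph{model} at $z$.

Consider the charts of time $-k$ centered in a compact subset of $\Omega$. Write the formal translate as $q=\sum_{j\ge1}Q_j(p,H)$, and the restriction of $X_{H'}$ to it as $\sum_{j\ge0}Y_j(p,H)$. Here $Q_j$ and $Y_j$ are homogeneous of degree $j$ in $H$. We claim that, for bounded $H$ and $H'$,
\begin{equation}\label{eq:QY}
\|Q_j\|_{C^r}\le2^{-jk}e^{o(k)},\qquad\|Y_j\|_{C^r}\le2^{-jk}e^{C_0k+o(k)},
\end{equation}
with $C_0$ independent of $j$ and $r$.

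On these plaques, $dH|_W$ has $C^r$ norm $O(2^{-k})$, since $H|_W$ is a fixed function composed with a contraction. By Lemma~\ref{lem:ext}(a), the field $X_{H'}$ has $C^r$ norm $O(e^{C_0k})$ along them. Take a good point with a frame of size $\Theta$. By \eqref{eq:model}, the jets of $a_l^H|_W$ at this point are $O(\Theta^C2^{-k})$. The coefficients of $X_{H'}$ in the frame are first integrals, and their jets along $W$ are $O(\Theta^Ce^{C_0k})$. By \eqref{eq:model} again, $Q_j$ and $Y_j$ are polynomials in these jets and in those of the frame. They have degree $j$ in the jets of the $a^H_l|_W$, and $Y_j$ is linear in the coefficients of $X_{H'}$. Lemma~\ref{lem:sample} now gives \eqref{eq:QY}.

Truncate both series at degree $N$, and divide the second by $e^{(C_0+1)k}$. By \eqref{eq:QY}, the results have bounded derivatives in $p$ and in the variable $2^{-k/2}H$. In overlapping charts of equal or consecutive times, they have the same $N$-jet in this variable at $0$. So for bounded $H$ the truncations differ on overlaps by
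\[
O\big(e^{(C_0+1)k}2^{-(N-r)k/2}\big)\quad\text{in }C^r.
\]
Glue the truncations of time $-k$ with a partition of unity. The glued object for $k+1$ is the image of that for $k$ under a diffeomorphism whose distance to the identity obeys the same bound. Returning to a fixed chart multiplies the bound by at most $e^{C_rk}$, with $C_r$ independent of $N$. For large $N$ the sequence therefore converges in $C^r$, and the limit does not depend on $N$.

We obtain a smooth submanifold $\cW\subset\A\times\G$ and smooth maps $Y_{H'}:\cW\to T\G$, linear in $H'$. Over compact sets, the slices of $\cW$ are $C^1$-close to the stable plaques in the charts of time $-k_0$, for $k_0$ large. So the slice over $H$ meets each leaf $W^u(z)$, $z\in\Omega$, in one point $e(H,z)$, which depends continuously on $(H,z)$.

At a good $z$, a homogeneous frame normalized at time $-k$ has size $e^{o(k)}$, and its jets are $e^{o(k)}$ on the whole unstable plaque. The computation above then shows that the model differs from its truncation by an error of the same order. Hence $(\cW,Y)$ has contact of infinite order with the model along $W^u(z)$.

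\emph{Step 2: a flat leaf.} The following properties hold in the models, hence everywhere by continuity. The fields $\widetilde Y_{H'}=(H',Y_{H'})$ are tangent to $\cW$ and commute. Their flows preserve the $1$-forms $\omega(Y_{H'},\cdot)$ on $\cW$. For $H'\in\A^s$, they also preserve the fields $(0,Y_{H'})$, which are tangent to $\cW$. Over $H\in\A^s$ the slice is $\Omega$, and $Y=X$ there. For such $H$ and for $H'\in\A_z^u$, the curve $t\mapsto(H+tH',e(H+tH',z))$ is an orbit of $\widetilde Y_{H'}$.

For $z\in A$, let $H_z\in\A^s$ satisfy $z=\exp(X_{H_z})x$. Consider the affine planes $\Pi_z=H_z+\A^u_z$, and put
\[
\cU=\{(H,z):z\in A,\ H\in\Pi_z\}.
\]
The map $(H,z)\mapsto(H,e(H,z))$ is a continuous injection of $\cU$ into the integral manifold of the $\widetilde Y_{H'}$ through $(0,x)$. It is open, by invariance of domain. So $(H,z)\mapsto H$ is a local homeomorphism $\cU\to\A$, which we use as a chart. In this chart $e:\cU\to\G$ is smooth, with derivative $H'\mapsto Y_{H'}$.

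The map $e$ is an immersion. Indeed, suppose that $Y_{H'}$ vanishes at a point of $\cU$. Then $\omega(X_{H'}(x),\cdot)$ vanishes on $E^s$, so $H'\in\A^s$. The invariance of $(0,Y_{H'})$ now gives $H'=0$. The tangent spaces of $e$ are split over good $z$, hence everywhere. Note that $\Pi_x=\A^u$ and $e(\Pi_x,x)=B$.

\emph{Step 3: stable leaves in $\cU$ are straight.} Let $y=e(H_y,x)$ be a good point of $B\setminus\{x\}$. Choose a subspace of $\fa_y$ in the way that $\A$ was chosen at $x$, and extend it along $W^s(y)$. Identify it with $\A$ so that its fields $X^y_H$ agree with $Y_H$ at $y$. Let $S_y=\{H:Y_H(y)\in E^s\}$ and $\Sigma=H_y+S_y$. Then $e_y(H_y+H)=\exp(X^y_H)y$ defines a proper embedding $e_y:\Sigma\to W^s(y)$.

At most one point $H^*\in\Sigma$ has $e_y(H^*)_-=x_+$. Let $\Sigma'$ be the component of $H_y$ in $\Sigma$ with this point removed. For $H\in\Sigma'$, put $z(H)=(e_y(H)_-,x_+)\in W$. We claim that for all $H\in\Sigma'$,
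\begin{equation}\label{eq:straight}
z(H)\in A,\quad H\in\Pi_{z(H)},\quad e(H,z(H))=e_y(H),\quad Y=X^y\text{ at this point.}
\end{equation}
This holds at $H_y$, and it is a closed condition because $A$ is closed in $W$. We show that it is open.

Near a point where it holds, $P=e^{-1}(W^s(y))$ is a smooth submanifold of dimension $d_s$. Indeed, $P$ lies in such a submanifold by the implicit function theorem. It fills that submanifold, because Peano's theorem gives curves tangent to $de^{-1}(E^s)$ over every direction, and their images stay in the stable leaf. The projection $P\to A$ is locally injective, hence open. So the points of $P$ over good $z$ are dense in $P$.

At such a point, $Y_{H'}$ agrees to first order along $\cU$ with $X_G$ for some $G\in\fa^u(z_-)$. By Lemma~\ref{lem:agree}, we can replace $G$ by an element of $\fa^s(y_+)$ with the same $2$-jet. So $Y_{H'}$ is a combination of the $X^y_H$, and its coefficients have zero derivative along $P$ at these points. By continuity the coefficients are constant. Thus $Y=X^y$ on $P$, the submanifold $P$ is an open piece of $\Sigma$, and $e=e_y$ on it. This proves \eqref{eq:straight}.

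\emph{Step 4: the contradiction.} Let $H\to\infty$ along a ray in $\Sigma'$. Then $e_y(H)_-\to y_+$, so $z(H)$ converges to $z^*(y)=(y_+,x_+)\in A$. Since $H\in\Pi_{z(H)}$, the direction of the ray lies in $\A^u_{z^*(y)}$. Such directions span $S_y$, and $d_s\geq d_u$. Hence $d_s=d_u$ and
\begin{equation}\label{eq:dirs}
\A^u_{z^*(y)}=S_y .
\end{equation}
In particular, $\Pi_{z^*(y)}$ is transverse to $\Pi_x$, so these two planes meet, although $z^*(y)\ne x$. We will show that the planes $\Pi_z$ are pairwise disjoint.

For $c\in\A^u$, define $\pi_c:A\to c+\A^s$ by $\{\pi_c(z)\}=\Pi_z\cap(c+\A^s)$. This is a local homeomorphism, and we must show that it is injective. That is clear if $c=0$ or $d_s=1$. So assume $c\ne0$ and $d_s\ge2$. It suffices to prove that $\pi_c$ is proper, and this follows once we show that $\Pi_z\to\A^s$ as $z\to\infty$.

By continuity, $z^*(y)\in A$ and \eqref{eq:dirs} hold for all $y\in B\setminus\{x\}$. The map $z^*$ extends to a continuous injection of spheres $B\cup\{\infty\}\to A\cup\{\infty\}$, which sends $x$ to $\infty$. It is onto, as the dimensions agree. Since $S_y\to\A^s$ as $y\to x$, we get $\A^u_z\to\A^s$ as $z\to\infty$.

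Now fix a good $y$. By \eqref{eq:dirs}, $\Sigma$ meets $\A^s$ in one point $H$. This point is not in $\Sigma'$: otherwise \eqref{eq:straight} would give $H=H_{z(H)}$ and $e_y(H)=z(H)\in W$, whereas $y\notin W$. Since $d_s\ge2$, it follows that $H^*$ exists and lies in $\A^s$. The map $H\mapsto z(H)$ extends to a continuous injection $\Sigma\cup\{\infty\}\to A\cup\{\infty\}$ sending $H^*$ to $\infty$, and this injection is also onto. So as $z\to\infty$, the plane $\Pi_z$ contains points tending to $H^*\in\A^s$. Together with the convergence of the directions, this gives $\Pi_z\to\A^s$.
\end{proof}

\subsection{Semisimple algebras}

\begin{proposition}\label{prop:ell}
Let $\ff$ be a parallel field of finite-dimensional semisimple Lie algebras for the Poisson bracket. Assume that $\cD_x=\{X_H(x):H\in\ff_x\}$ is a symplectic subspace. Let $\mu(x)\in\ff_x$ be dual, under the Killing form, to evaluation at $x$. Then $\mu(x)$ is semisimple, its centralizer is $\{H:X_H(x)=0\}$, and $\ad\mu(x)$ has no nonzero purely imaginary eigenvalue.
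\end{proposition}

\begin{proof}
Write $\fz(\cdot)$ for centralizers in $\ff_x$. Since $\cD_x$ is symplectic, $X_H(x)=0$ if and only if $\{H,\ff_x\}$ vanishes at $x$. This says that $H\in\fz(\mu)$. Multiplication by the weight is an inner derivation $\ad\sE'$ of $\ff_x$, and $\fz(\sE')\subset\fz(\mu)$ because $T_x\G$ has no weight $0$. So $\mu$ commutes with a Cartan subalgebra and is semisimple. No simple ideal lies in $\fz(\mu)$, since such an ideal is normalized by $\fg_x$ and Lemma~\ref{lem:homog} applies. If $\dim\cD=2$, then $\ff_x\cong\mathfrak{sl}_2(\R)$ and $\mu$ is a multiple of $\sE'$, so we are done. Assume $\dim\cD\geq4$.

\emph{Step 1: realization.} Let $\eta$ be the forward endpoint of a good point, and let $H\in\ff^s(\eta)$. Choose $r_0$ such that elements of $\ff_x$ are determined by the $r_0$-jets of their fields. In the charts of time $-k$ centered on the stable leaf, write $H=\sum_jH_j(p)q^j$. At a good point, $H$ is a constant combination of a frame, with coefficients $O(\Theta^Ce^{C_0k})$, where $C_0$ depends only on $r_0$. Lemma~\ref{lem:sample} gives $\|H_j\|_{C^r}\le e^{C_0k+o(k)}$ for all $j$ and $r$.

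A compact subset of $\G_\eta=\{w:w_-\ne\eta\}$ lies in the regions $|q|\le C2^{-k}$ of these charts. There, the truncations of degree $N$ in $q$ agree on overlaps up to $O(e^{(C_0+1)k}2^{-(N-r)k})$ in $C^r$. As in the previous proof, they glue and converge to a smooth function on $\G_\eta$. On a good unstable leaf, its jets are those of an element of $\ff^u(\xi)$, by Lemma~\ref{lem:transport}(a).

We get a Lie algebra of smooth functions on $\G_\eta$, with a moment map $\mu$. By ergodicity and continuity, $\ad\mu$ has constant characteristic polynomial and is killed by a fixed square-free polynomial. So $\mu$ is an equivariant submersion into a single closed adjoint orbit $\mathcal Q$. In particular, a finite jet at any point determines an element of the algebra. The algebras obtained for $\eta$ and $\eta'$ have the same jets almost everywhere. So they are related by a matrix with zero derivative, and they coincide on the connected set $\G_\eta\cap\G_{\eta'}$.

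We thus have a $\Gamma$-invariant Lie algebra $\ff\subset C^\infty(\G)$. Its fields span a smooth integrable split distribution $\cD$, and $\mu$ is a symplectic local diffeomorphism from each leaf to $\mathcal Q$. The stable and unstable parts of $\cD$ have the same dimension, which is at least $2$. We call their leaves \emph{subleaves}.

\emph{Step 2: subleaves are proper.} Each $\zeta\in\cD_w$ equals $X_H(w)$ for a unique $H\in[\mu(w),\ff]$. Let $\exp_w\zeta$ be the image of $w$ under the time-one flow of $H$. By cocompactness, this map is a uniformly smooth embedding on a ball of uniform size in every chart. A vector $\zeta\in\cD_w\cap E^u$ is exponentially small at time $-k$. So $\exp_w\zeta$ is defined and lies in $W^u(w)$, and $\exp_w$ parametrizes the whole unstable subleaf.

This parametrization is proper, locally uniformly in $w$. To see this, go back to the first time $-k$ at which $\zeta$ enters the uniform ball. If $k>0$, then $\exp_w\zeta$ is at a definite distance from $w$ at that time. So $k$ is bounded if $\exp_w\zeta$ is. It follows that lying on the same unstable subleaf is a closed relation. The same holds for stable subleaves.

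The map $\zeta\mapsto\mu(\exp_w\zeta)=e^{\pm\ad H}\mu(w)$ on $\cD_w\cap E^u$ is also proper, locally uniformly in $w$. By continuity it suffices to bound $H$ at good $w$. There $H\in[\mu,\fn]$, where $\fn$ is the part of $\ff$ with negative weights. This is the nilradical of a parabolic subalgebra containing $\mu$, so it ranges over a compact family. Let $\fn^j$ be its lower central series. Suppose that $H=H_1+H_2$, with $H_1\in[\mu,\fn]$ bounded and $H_2\in[\mu,\fn^j]$. Then
\[
e^{\pm\ad H}\mu\equiv e^{\pm\ad H_1}\mu\pm[H_2,\mu]\pmod{\fn^{j+1}}.
\]
The inverse of $\ad\mu$ on its image is a fixed polynomial in $\ad\mu$. So if the left side is bounded, then $H_2$ is bounded modulo $[\mu,\fn^{j+1}]$. We conclude by induction on $j$.

\emph{Step 3: each leaf covers $\mathcal Q$.} Let $C(w)\subset\partial$ be the closure of the set of forward endpoints of the unstable subleaf of $w$. Let $w'$ be on the stable subleaf of $w$, and consider the points $y$ of the unstable subleaf of $w$ with $y_+\ne w'_-$. They form a connected dense subset of it. Among them, consider those for which $(w'_-,y_+)$ lies both on the stable subleaf of $y$ and on the unstable subleaf of $w'$. This condition holds at $w$. It is closed by Step 2, and open by the local product structure of the leaf. Hence $C(w)\subset C(w')$. By symmetry, $C$ is constant on each leaf $\Lambda$.

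The set $C$ has more than one point, so there is a compact subset of $\G$ that meets every unstable subleaf of $\Lambda$. By Step 2, a subset of $\Lambda$ on which $\mu$ is bounded is relatively compact in $\G$. So paths in $\mathcal Q$ lift to $\Lambda$, and $\mu:\Lambda\to\mathcal Q$ is a covering.

\emph{Step 4: conclusion.} Write $\mu=\mu_h+\mu_e$ for the decomposition into commuting hyperbolic and elliptic parts at a good point. Let $K'$ be a maximal compact subgroup of the connected centralizer of $\mu_h$, with $\mu_e$ in its Lie algebra. The orbit $K'\mu$ is a compact, simply connected, symplectic submanifold of $\mathcal Q$. It lifts to $\Lambda$. Since $\omega$ is exact, this orbit is a point.

Suppose that $\mu_e$ has a nonzero component in a simple ideal $\mathfrak s$ of $\fz(\mu_h)$. This component centralizes a maximal compact subalgebra of $\mathfrak s$. So $\mathfrak s$ is not compact, and that subalgebra, being maximal in $\mathfrak s$, equals $\mathfrak s\cap\fz(\mu)$. The component of $\sE'$ in $\mathfrak s$ lies in it and has real eigenvalues, so it vanishes. Then $\mathfrak s\subset\fz(\sE')\subset\fz(\mu)$, which is absurd. Thus $\fz(\mu_h)=\fz(\mu)$, as required.
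\end{proof}

\section{Structure of the symmetry algebra}\label{sec:structure}

Let $\bar\fg_x=\fg_x/\R$. Let $\fh_x=\{H\in\bar\fg_x:X_H(x)=0\}$ be the isotropy subalgebra, and let $\chi_x(H)=\Box H(x)$. The form $\chi_x$ is bounded in all charts, so it vanishes on homogeneous elements of nonzero weight.

\begin{theorem}\label{thm:structure}
For any negatively curved metric and almost every $x$, the following hold.
\begin{enumerate}
\item[(a)] No nonzero closed ideal of $\bar\fg_x$ lies in $\ker\chi_x$.
\item[(b)] The subalgebra $\fh_x$ is determined by the topological Lie algebra $\bar\fg_x$ and the form $\chi_x$, by a rule that does not depend on the metric.
\end{enumerate}
\end{theorem}

We will use Proposition~\ref{prop:flat} mostly in the following form.

\begin{lemma}\label{lem:noab}
Let $\fa$ be as in Lemma~\ref{lem:natural}, with $\{\fa,\fa\}\subset\R$, and suppose that the flip preserves $\fa$. Then $\fa\subset\R$.
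\end{lemma}

\begin{proof}
The flip exchanges the stable and unstable parts of $\cD$, so $\cD=0$ by Proposition~\ref{prop:flat}. By Lemma~\ref{lem:homog}, the fields $X_H$ vanish identically.
\end{proof}

We now drop the index $x$ and complexify. Let $T^*$ be the cotangent space, with its symplectic form, and write $\perp$ for symplectic orthogonals. Let $\gr_k\subset S^kT^*$ be the space of leading terms of $\fg\cap\fm^k$. Thus $\gr_1=T^*$ and $\gr_2=\fl$. Following Guillemin \cite{Gu70}, consider the \emph{characteristic variety}
\[
\Xi=\{\theta\in T^*:\theta^k\in\gr_k\text{ for all }k\}.
\]
Let $V$ be its span. Both $\Xi$ and $V$ are $\fl$-invariant.

By Lemma~\ref{lem:homog}, an $\fl$-invariant subspace $U\subset T^*$ defines an invariant Pfaffian system. The obstruction to its integrability is an $\fl$-equivariant map $U\to\Lambda^2(T^*/U)$, which we call the \emph{torsion} of $U$.

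\begin{lemma}\label{lem:char}
The space $V$ is an orthogonal direct sum of $\fl$-invariant symplectic subspaces $V_1,\dots,V_m$, each contained in $\Xi$. Possibly $m=0$.
\end{lemma}

\begin{proof}
If $\theta,\theta'\in\Xi$ are not orthogonal, then $\{\theta^{a+1},\theta'^{b+1}\}$ is a nonzero multiple of $\theta^a\theta'^b$. So their span lies in $\Xi$. Since $\Xi$ is closed, it follows that if $\theta\in\Xi$ is not orthogonal to a linear subspace $U\subset\Xi$, then $U+\C\theta\subset\Xi$.

Let $V_1,\dots,V_m$ be the maximal non-isotropic linear subspaces in $\Xi$. By what precedes, they are mutually orthogonal, and $V=V_0+\sum V_j$ with $V_0=V\cap V^\perp$. They are finite in number, hence $\fl$-invariant. It remains to show that $V_0=0$.

First, $V$ is integrable. Let $\mathcal I$ be the left ideal of formal differential operators that kill $\fg$. By Lemma~\ref{lem:homog}, applied to the modules generated by the jets of $\fg$, the symbol ideal $\gr\mathcal I$ has constant coefficients in a formal frame, and its fiber is $\bigoplus_k\operatorname{Ann}(\gr_k)$. The zero set of this fiber is $\Xi$. Gabber's theorem \cite{Ga} states that, for a filtered $\mathbb Q$-algebra with commutative Noetherian associated graded ring, the radical of the symbol ideal of a left ideal is closed under the Poisson bracket. The degree one part of this radical is the invariant distribution annihilated by $V$. So this distribution is involutive.

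Next, $V_0$ is integrable. Choose a complement $U_j$ of $V_j\cap V_0$ in $V_j$. It is symplectic, and $\mathfrak{sp}(U_j)=S^2U_j\subset\fl$. The algebra $\bigoplus\mathfrak{sp}(U_j)$ acts trivially on $(\bigoplus U_j)^\perp$, which contains $V_0$. As $V$ is integrable, the torsion of $V_0$ takes values in $(V/V_0)\wedge(T^*/V_0)$. The invariants of $\bigoplus\mathfrak{sp}(U_j)$ in this space are spanned by the symplectic bivectors of the spaces $(V_j+V_0)/V_0$. These have weight $0$, while $V_0$ has no weight $0$. So the torsion vanishes.

The real functions whose differentials lie in the system $V_0$ Poisson commute, because $V_0$ is isotropic. They form a field as in Lemma~\ref{lem:noab}, so they are constant. By the formal Frobenius theorem, $V_0=0$.
\end{proof}

\begin{lemma}\label{lem:product}
The formal symplectic disc at $x$ is a product of formal symplectic discs with function algebras $\cO'$, $\cO_1,\dots,\cO_m$, in such a way that
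\[
\bar\fg=\ff\oplus\bigoplus_{j=1}^m\cO_j/\C .
\]
Here $\ff\subset\cO'/\C$ is finite dimensional, semisimple, and transitive on its factor.
\end{lemma}

\begin{proof}
Put $V'=V^\perp$. The torsion of $V_j$ vanishes by $\mathfrak{sp}(V_j)$-equivariance. That of $V'$ takes values in the span of the symplectic bivectors of the $V_j$, so it vanishes by the weight argument above. The algebras of first integrals $\cO_j$ and $\cO'$ of these systems commute with one another, and give the product decomposition. The algebra $\fg$ preserves each of them. So each $H\in\fg$ is a sum $H'+\sum H_j$ of functions on the factors.

The spaces $\gr_k\cap S^kV'$ are stable under differentiation, and $\Xi\cap V'=0$. By the Nullstellensatz, they vanish for large $k$. So the ideal $\ff=\bar\fg\cap(\cO'/\C)$ is finite dimensional.

Since $S^kV_j\subset\gr_k$ for all $k$, successive approximation shows that any $H_j\in\cO_j\cap\fm^k$, with $k\geq1$, are the components of some $H\in\fg\cap\fm^k$. Taking $k=2$ and using the transitivity of $\fg$, we see that $\ff$ is transitive on its factor.

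Now take $k$ large. Then $[H,\ff]\subset\ff\cap\fm^{k-1}=0$. So $X_{H'}$ vanishes at the origin and commutes with a transitive algebra, which forces $H'=0$. Thus $\cO_j\cap\fm^k\subset\fg$. Bracketing with an element of $\fg$ for which $dH_j(x)\ne0$ maps $\cO_j\cap\fm^k$ onto $\cO_j\cap\fm^{k-1}$. Hence $\cO_j\subset\fg$, and the decomposition of $\bar\fg$ follows.

The Hamiltonian algebras $\cO_j/\C$ are topologically simple \cite{Gu68}. So $\ff$ is the largest finite-dimensional ideal of $\bar\fg$, and it is defined over $\R$. If its radical were nonzero, the last nonzero term of the derived series of the radical would contradict Lemma~\ref{lem:noab}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
The isotropy subalgebra is the sum of those of the factors, and a nonzero closed ideal contains a simple factor. So we treat the factors separately.

On $\cO_j/\C$, the form $\chi$ takes the component of $\sE$ to minus the sum of the positive weights of $V_j$, which is not zero. The isotropy subalgebra is the largest proper open subalgebra. Indeed, an open subalgebra contains some $\cO_j\cap\fm^k$. If it also contains an element with nonzero differential at $x$, then it is everything, as in the previous proof.

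Now consider the real form of $\ff$. The derived algebra of its preimage in $\fg$ is isomorphic to it, and is a parallel field by Lemma~\ref{lem:natural}. Proposition~\ref{prop:ell} applies. It shows that the isotropy subalgebra of $\ff$ is $\fz(\mu_h)$, and that the tangent space of the factor is $\fn_+\oplus\fn_-$, where $\fn_\pm$ are the sums of the positive and of the negative eigenspaces of $\ad\mu_h$.

Each of $\fn_\pm$ defines an invariant Lagrangian distribution on this factor, which is integrable because $\fz(\mu_h)\oplus\fn_\pm$ is a subalgebra. The functions in $\cO'$ that are constant along it Poisson commute, and form a parallel field by Lemma~\ref{lem:natural}. By Proposition~\ref{prop:flat}, $\fn_+$ and $\fn_-$ are the stable and unstable spaces of the factor, in some order.

Consequently $\chi$ vanishes on $\fn_\pm$, and equals $\pm\operatorname{tr}(\ad(\cdot)|_{\fn_+})$ on $\fz(\mu_h)$. The sum of the roots of the nilradical of a parabolic subalgebra is orthogonal to the roots of the Levi factor, and has positive product with those of the nilradical. So the isotropy subalgebra is $\{H\in\ff:\chi([H,\ff])=0\}$. It contains no simple ideal of $\ff$, so $\chi$ vanishes on none of them.
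\end{proof}

\section{Rigidity results}\label{sec:rigidity}

Assume that $\mathcal P_{g_1}=\mathcal P_{g_2}$. Let $h$ be the identity of $\G$, viewed as a map from the smooth structure of $g_1$ to that of $g_2$.

\begin{proposition}\label{prop:one}
The map $h$ is smooth on an open subset of some unstable leaf.
\end{proposition}

\begin{proof}
Let $x$ be good, and consider $\fg_x^{12}$ modulo the constants of both factors. The kernel of its projection to $\bar\fg^2_x$ is a closed ideal of $\bar\fg_x^1$. By Proposition~\ref{prop:chi}, $\chi_1$ vanishes on it, so it is zero by Theorem~\ref{thm:structure}(a). The same holds for the other projection. Both projections are continuous bijections of linearly compact spaces, hence homeomorphisms. So $\fg_x^{12}$ gives an isomorphism $(\bar\fg^1_x,\chi_1)\to(\bar\fg^2_x,\chi_2)$. By Theorem~\ref{thm:structure}(b),
\begin{equation}\label{eq:iso}
X_{H_1}(x)=0\iff X_{H_2}(x)=0\qquad\text{for }(H_1,H_2)\in\fg_x^{12}.
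\end{equation}

The elements of $\fg_x^{12}$ with negative weights generate a unipotent group acting on $W_1^u(x)\times W^u_2(x)$. The orbit $O$ of $(x,x)$ is a closed submanifold. By \eqref{eq:iso} and transitivity, it is the graph of a smooth diffeomorphism near $(x,x)$.

The flow of $X_{\sE_x}$ normalizes this group and fixes $(x,x)$, so it preserves $O$. By \eqref{eq:EE}, so does the flow of $X_{\sE_y}$, for good $y\in W^u(x)$. This flow contracts the whole product to $(y,y)$ in negative time. Hence $(y,y)\in O$. By continuity, $O$ contains the graph of $h$ on $W^u(x)$.
\end{proof}

Without bunching, smoothness does not pass directly from one leaf to the others. We use an approximation by polynomials on blocks of iterates, in the spirit of Yomdin \cite{Yo}.

\begin{proposition}\label{prop:smooth}
The map $h$ is a $C^\infty$ diffeomorphism.
\end{proposition}

\begin{proof}
Let $\theta$ be a H\"older exponent of $h$ in the charts. Fix $s>0$. Let $x\in\G$, let $\delta$ be small, and put $k=\lceil(s/\theta)\log_2(1/\delta)\rceil$.

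By minimality, the strong stable leaf of $f^{-k}v$ meets, within bounded distance, the flow saturation of a $\Gamma$-translate of a fixed compact piece of the set given by Proposition~\ref{prop:one}. So there is $x'\in W^s(x)$, at distance $O(2^{-k})$ from $x$, such that $h$ is uniformly smooth on a ball of uniform size in the unstable plaque of time $-k$ at $x'$. The unstable plaques of time $0$ at $x$ and $x'$ are $O(2^{-k})$-close. Viewing them as graphs over the $q$-axis, the two restrictions of $h$ therefore differ by $O(2^{-\theta k})=O(\delta^s)$.

On the $\delta$-ball at $x'$, the map $h$ is a composition of $2k+O(1)$ uniformly smooth maps fixing $0$. We go back $k$ steps for $g_1$, apply $h$ at time $-k$, and go forward $k$ steps for $g_2$. Since $h$ is H\"older at every intermediate time, each partial composition sends the $\delta$-ball into the ball of radius $C\delta^\theta$.

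Group these maps into blocks of length about $\eps\log(1/\delta)$. For small $\eps$, independent of $r$, each block is defined on the ball of radius $2C\delta^\theta$, and has $C^r$ norm $O(\delta^{-\theta r/2})$ there. The number $b$ of blocks is bounded in terms of $s$. Replace each block by its Taylor polynomial of degree $r-1$. Each replacement causes an error $O(\delta^{\theta r/2})$, which the later blocks amplify by $O(\delta^{-\theta b/2})$. For large $r$, the total error is $O(\delta^s)$, and the result is a polynomial of degree at most $r^b$.

By Lemma~\ref{lem:camp}, $h$ is uniformly smooth along unstable leaves. By the flip, it is so along stable leaves. Journ\'e's theorem \cite{Jo} states that a function which is uniformly smooth along two transverse continuous foliations with uniformly smooth leaves is smooth. So $h$ is smooth, and by symmetry so is $h^{-1}$.
\end{proof}

\begin{proposition}\label{prop:length}
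The ratio $\mathcal L_{g_2}/\mathcal L_{g_1}$ is constant.
\end{proposition}

\begin{proof}
Both $\omega_1$ and $\omega_2$ are now smooth forms on the same manifold. The characteristic polynomial of $\omega_1^{-1}\omega_2$ is continuous and $\Gamma$-invariant, hence constant. So $\omega_c=\omega_2-c\,\omega_1$ is nondegenerate for all but finitely many $c$. If the ratio is not constant, choose such a $c$ and elements $\gamma,\gamma'\in\Gamma$ with
\[
\mathcal L_{g_2}(\gamma)>c\,\mathcal L_{g_1}(\gamma),\qquad\mathcal L_{g_2}(\gamma')<c\,\mathcal L_{g_1}(\gamma').
\]
Their attracting fixed points $\xi,\xi'$ are distinct.

Let $G_i$ be twice the Gromov product of $g_i$ on $\partial$, and put $G=G_2-cG_1$. For $\eta$ in a compact fundamental domain of $\gamma$ on $\partial$ minus its fixed points, we have $G_i(\xi,\gamma^k\eta)=2k\mathcal L_{g_i}(\gamma)+O(1)$ as $k\to+\infty$. The same holds for $\xi'$ and $\gamma'$. So the function
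\[
u(\eta)=G(\xi,\eta)-G(\xi',\eta)
\]
tends to $+\infty$ at both $\xi$ and $\xi'$. It attains a minimum at some $\eta_0\in\partial\setminus\{\xi,\xi'\}$.

Up to a universal sign, $u(\eta)-u(\eta_0)$ is the $\omega_c$-area of the quadrilateral with stable and unstable sides and vertices $x=(\xi,\eta_0)$, $y=(\xi,\eta)$, $(\xi',\eta)$ and $z=(\xi',\eta_0)$; see \cite{Ot92,Ha}. In the chart of a large time $k$ at $x$, the point $z$ is at a small distance $a$ from $x$. For $y$ at distance $a$ from $x$, the area is $\pm\omega_c(y,z)+o(a^2)$, by uniform continuity of $E^s$ and $E^u$. By cocompactness, $\omega_c$ pairs these two Lagrangian spaces with a uniform lower bound. So the area takes both signs, which contradicts the minimality of $u(\eta_0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemma~\ref{lem:K} shows that (i) and (ii) are equivalent. A smooth conjugacy as in (iii) conjugates the linearized return maps of corresponding closed orbits, which gives (i).

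Assume (i). By Proposition~\ref{prop:length}, $\mathcal L_{g_2}=c\,\mathcal L_{g_1}$. The Liv\v sic theorem then gives a continuous conjugacy $\Phi$ from $\phi^t_{g_1}$ to $\phi_{g_2}^{ct}$ that covers $h$. It preserves the strong stable and unstable leaves, whose lifts project diffeomorphically to leaves in $\G$. By Proposition~\ref{prop:smooth}, $\Phi$ is uniformly smooth along these leaves, and it is so along orbits. Two applications of Journ\'e's theorem show that $\Phi$ is smooth. The same applies to $\Phi^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:local} and~\ref{thm:global}]
If $\mathcal P_g=\mathcal P_{g_0}$, Theorem~\ref{thm:main} gives $c>0$ such that $c^{-2}g$ and $g_0$ have the same marked length spectrum. If $g$ is $C^N$-close to $g_0$, then $c$ is close to $1$, so $c^{-2}g$ is $C^N$-close to $g_0$ too. By \cite{GL}, for $N>3n/2+8$, a smooth metric that is sufficiently $C^N$-close to $g_0$ and has its marked length spectrum is the pullback of $g_0$ by a diffeomorphism homotopic to the identity. This proves Theorem~\ref{thm:local}.

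Conformal negatively curved metrics with the same marked length spectrum are equal \cite{Ka}. A negatively curved metric with the marked length spectrum of a locally symmetric one is isometric to it by a map homotopic to the identity \cite{Ha,BCG}. This proves Theorem~\ref{thm:global}.
\end{proof}

\end{document}
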